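\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathcal U}
\newcommand{\NN}{\mathcal N}

\begin{document}
\title[Moving targets on abelian varieties]{Greatest common divisors and moving targets on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of coprime polynomials at $S$-units are known to have small greatest common divisor, with geometric exceptions, even when the coefficients move slowly with the point. The analogue for a group of finite rank in an abelian variety is proved, with linear dependence on the height of the coefficients. The same argument extends Faltings' approximation theorem to moving targets, and bounds the height of an integral point linearly in the height of the divisor removed. The proofs use Vojta's method on products of moving subvarieties, the product theorem, and three dimension counts.
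\end{abstract}
\maketitle

\section{Introduction}

Let $a$ and $b$ denote multiplicatively independent positive integers. Bugeaud, Corvaja and Zannier \cite{bcz} proved that
\begin{equation}\label{bczeq}
\log\gcd(a^n-1,b^n-1)=o(n).
\end{equation}
The left-hand side measures how close $(a^n,b^n)$ is to the target $(1,1)$, summed over all primes. Corvaja and Zannier \cite{cz} and Levin \cite{levin} replaced this target by any subvariety of codimension at least two in a torus. Grieve and Wang \cite{gw} then allowed the target to move, provided that its height is negligible beside that of the point. Their work rests on the moving forms of the theorems of Roth and Schmidt (see \cite{vojta-moving}, \cite{ru-vojta}).

Each of these statements makes sense with an abelian variety in place of the torus. The numbers $a^n-1$ become the terms of an elliptic divisibility sequence, and $n$ becomes $n^2$. Silverman \cite{silverman} deduced the analogue of (\ref{bczeq}) from Vojta's conjecture for blow-ups. McKinnon \cite{mckinnon} treated certain blow-ups of the square of an elliptic curve of rank one, and Yamanoi \cite{yamanoi} proved the counterpart for holomorphic curves. At a single place, a fixed target is handled by the approximation theorem of Faltings \cite{faltings}.

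Our first aim is to prove the abelian analogue of the theorem of Grieve and Wang. The second is to let the target move in Faltings' theorem. The main results follow; the notation is explained in Section \ref{background}. Throughout, $A\subset\PP^N$ is an abelian variety over $\Qb$ with canonical height $\hat h$, and $\hat h_B$ denotes the canonical height of the image of a point in $A/B$.

\medskip
\noindent{\bf Theorem} (see Section \ref{targets})
{\it Let $\Gamma\subset A(\Qb)$ be a group of finite rank, and fix $\delta\ge1$ and $\epsilon>0$. There are a constant $C$ and finitely many proper abelian subvarieties $B_j$ with the following property. For any $x\in\Gamma$ and any tuple $F$ of forms of degree $\delta$ which is coprime on $A$, either

\noindent1. $\hat h_{B_j}(x)\le C(h(F)+1)$ for some $j$, or

\noindent2. $F(x)\ne0$, and the logarithmic greatest common divisor of $F(x)$ is at most $\epsilon\hat h(x)$.}
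\medskip

At finitely many places a divisor may be used as the target, and no exceptional subvarieties are needed.

\medskip
\noindent{\bf Theorem} (see Section \ref{targets})
{\it Suppose $A\subset\PP^N$ is defined over a number field $K$. Fix a finite set $S$ of places of $K$, and $\delta\ge1$, $\epsilon>0$. There is a constant $C$ such that
\[
\sum_{v\in S}\lambda_v(P,x)\le\epsilon\hat h(x)+C(h(P)+1)
\]
for all $x\in A(K)$ and all forms $P$ over $K$ of degree $\delta$ with $P(x)\neq0$.}
\medskip

For a fixed target, the second theorem is that of Faltings, and the first gives the inequality predicted in \cite{silverman}. We claim no priority for either of these special cases. Our subject is the dependence on the target, and Example \ref{sharp} shows that linear dependence is the correct order in the second theorem. The constants are ineffective, and nothing is proved when $A$ itself varies.

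The method is that of Vojta \cite{vojta-compact} and Faltings \cite{faltings}. Sections are represented by polynomials, as in Bombieri \cite{bombieri} and R\'emond \cite{remond-vojta}. Small coefficients are organized by an ultrapower, a device which goes back to Robinson and Roquette \cite{rr}. For greatest common divisors, the auxiliary section is made to vanish along the target in each of the $m$ factors separately. In codimension two, each factor uses up only a proportion $O(m^{-2})$ of the sections. As a result, the $m$ points need not be close to their targets at the same primes.

\section{Definitions and background on heights}\label{background}

Absolute values on a number field $K$ extend the usual ones on $\mathbb Q$. Every sum over places $v$ is taken with the weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, in a field containing all the numbers concerned. For a tuple $\xi$, write $\|\xi\|_v$ for the largest absolute value of an entry, and put
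\[
h(\xi)=\sum_v\log\|\xi\|_v,\qquad h^+(\xi)=\sum_v\log^+\|\xi\|_v.
\]
A polynomial, or a tuple of polynomials, is identified with the tuple of all its coefficients. The symbol $c_v$ denotes a quantity equal to $1$ at finite places and to a suitable constant at infinite places.

Let $A$ be embedded in $\PP^N$, with coordinates $T_0,\dots,T_N$, by a symmetric very ample line bundle $L$. The canonical height $\hat h=h+O(1)$ is a positive definite quadratic form on $A(\Qb)\otimes\mathbb R$. Fix such an embedding of each quotient $A/B$ to define $\hat h_B$.

\begin{definition}
Let $F=(F_1,\dots,F_r)$ be forms of degree $\delta$. Call $F$ {\sl coprime} on a variety $X$ if its common zeros on $X$ form a set of codimension at least two, possibly empty. If $F(x)\ne0$, put
\[
\lambda_v(F,x)=\log\frac{\|F\|_v\|x\|_v^{\delta}}{\|F(x)\|_v},
\]
and define the {\sl logarithmic greatest common divisor} to be
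\[
G(F,x)=\sum_v\lambda_v(F,x)=\delta h(x)+h(F)-h(F(x)).
\]
\end{definition}

If $x$ and $F$ are primitive integer vectors, then the finite places contribute exactly $\log\gcd(F_1(x),\dots,F_r(x))$.

Two standard results are needed. The first is Siegel's lemma, in a form which follows from \cite{bv}.

\begin{lemma}\label{siegel}
Consider homogeneous linear equations in $n$ unknowns over a number field $K$, each of height at most $t$. If the solutions form a space of dimension at least $\beta n>0$, then there is a non-zero solution of height at most $\beta^{-1}(t+\log n)+c(K)$.
\end{lemma}

Let $\Phi$ be a non-zero form on $(\PP^u)^m$ of multidegree $(d_1,\dots,d_m)$. Its {\sl index} at a point is the least value of $\sum_i|\alpha_i|/d_i$ over the monomials $z_1^{\alpha_1}\cdots z_m^{\alpha_m}$ in its Taylor expansion there. The second result is Faltings' product theorem \cite[Sect.~3]{faltings}; explicit versions are given in \cite{evertse} and \cite{remond-product}. The proper subvariety which it produces is enlarged here to a hypersurface, by specializing its Chow form.

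\begin{theorem}\label{product}
Given $m\ge2$, $u\ge1$ and $\sigma>0$, there is a constant $C_1$ with the following property. Suppose $\Phi$ is defined over $\Qb$ and has index at least $\sigma$ at $(w_1,\dots,w_m)\in\PP^u(\Qb)^m$, and that $d_i/d_{i+1}\ge C_1$ for $i<m$. Then, for some $i$, there is a non-zero form $\Phi'$ on $\PP^u$ which vanishes at $w_i$ and satisfies
\[
\deg\Phi'\le C_1,\qquad d_ih(\Phi')\le C_1\bigl(h(\Phi)+d_1+\dots+d_m\bigr).
\]
\end{theorem}

For positive integers $a=(a_1,\dots,a_m)$, let $\psi_a$ denote the morphism from $A^m$ to projective space given by $(x_i)\mapsto(a_ix_i+a_jx_j)_{i<j}$ followed by the Segre embedding.

\begin{lemma}\label{formulae}
There is a constant $C=C(A,m)$ and, for each $\eta\in(0,1)$, a set $\mathcal A_\eta$ of positive integers and a constant $c(\eta)\ge1$, with the following properties.

\noindent1. For every large $y$ there is an $a\in\mathcal A_\eta$ with $(1-\eta)y\le a^2\le y$.

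\noindent2. If $a\in\mathcal A_\eta^m$, then near any given point $\psi_a$ is represented by a tuple $\Psi$ of multihomogeneous forms, not all zero at that point, of degree at most $Ca_i^2$ in the $i$th set of variables, with $h^+(\Psi)\le c(\eta)\sum_ia_i^2$.
\end{lemma}

\begin{proof}
There is a $q_0\ge2$ such that, for $q\ge q_0$, every section of $[q]^*L\cong L^{q^2}$ is a form. So $[q]$ is given on all of $A$ by forms of degree $q^2$. Let $\mathcal A_\eta$ consist of the numbers $qq_0^j$ with $j\ge0$ and $q_0\le q\le q_1$. The first property holds once $q_1$ is large in terms of $\eta$.

Summing a geometric series shows that the $j$th iterate of the forms for $[q_0]$ has height $O(q_0^{2j})$. Thus, for $a\in\mathcal A_\eta$, the map $[a]$ is given by forms of degree $a^2$ and height $O_\eta(a^2)$. Now compose with one of a fixed finite set of addition formul{\ae} covering $A\times A$.
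\end{proof}

\section{Small coefficients}\label{small}

Fix a non-principal ultrafilter $\UU$ on $\mathbb N$. Limits over $n$ are taken along $\UU$, and `almost all $n$' means all $n$ in some member of $\UU$. Let $\Omega$ denote the ultrapower of $\Qb$. We use freely the fact that a constructible condition holds over $\Omega$ if and only if it holds for almost all $n$.

Let $x=(x_n)\in A(\Omega)$, with every $x_n$ in a fixed group $\Gamma$ of finite rank, and assume that $H_n=\hat h(x_n)\to\infty$.

\begin{definition}
The field of {\sl small} elements is
\[
k=\{(\xi_n)\in\Omega\mid\lim h^+(\xi_n)/H_n=0\}.
\]
The {\sl locus} of $x$ is the smallest closed subvariety $X$ of $A$, defined over $k$, which contains $x$.
\end{definition}

The usual height inequalities show that $k$ is an algebraically closed field containing $\Qb$. The locus is irreducible, and its dimension $u$ is positive because $x\notin A(k)$. Write $\Delta$ for its degree. Spread $X$ out to a flat family with geometrically integral fibres over an irreducible $\Qb$-variety. For almost all $n$ this gives a fibre $X_n\subset A$, of dimension $u$ and degree $\Delta$, which contains $x_n$.

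Make a linear change of coordinates over $\mathbb Q$ so that $\pi=(T_0:\dots:T_u)$ is defined everywhere on $X$. This changes heights and the functions $\lambda_v$ by bounded amounts, so it does not affect any of the limits below. Now $\pi:X\to\PP^u$ is finite of degree $\Delta$. For $j>u$, the coordinate $T_j$ satisfies on $X$ an irreducible homogeneous equation
\[
R_j(T_0,\dots,T_u,T_j)=0
\]
over $k$, monic in $T_j$. Write $R=(R_j)$, and $R^{(n)}$ for the corresponding equations on $X_n$.

Call a point of $X$ {\sl regular} if $T_0$ and all the $\partial R_j/\partial T_j$ are non-zero there, and normalize such points to have $T_0=1$. The regular points form a dense open set. So $x$ is regular, and we may fix a regular point $y=(y_n)\in X(k)$.

\begin{lemma}\label{generic}
For each $D$ there is an $\eta_0>0$ such that, for almost all $n$, no non-zero form of degree at most $D$ and height at most $\eta_0H_n$ vanishes at $\pi(x_n)$.
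\end{lemma}

\begin{proof}
Otherwise there are such forms $\Phi_n$ with $\lim h(\Phi_n)/H_n=0$. Scale each to have a coefficient equal to $1$. They then define a non-zero form over $k$ which vanishes at $\pi(x)$, and hence on $\pi(X)=\PP^u$.
\end{proof}

For a formal power series $f=\sum f_\alpha z^\alpha$, let $\|f\|_{v,\rho}$ denote the supremum of the numbers $|f_\alpha|_v\rho^{|\alpha|}$ if $v$ is finite, and their sum if $v$ is infinite. These norms are submultiplicative. The same notation is used with one radius for each of several sets of variables. The next lemma is a form of Eisenstein's theorem.

\begin{lemma}\label{eisenstein}
Let $\xi$ be a regular point of $X_n$. Then $z_l=T_l/T_0-\xi_l$, for $1\le l\le u$, are local parameters at $\xi$. Write $\phi_j(z)$ for the expansion of $T_j/T_0$. There are radii $\rho_v\le1$, almost all equal to $1$, with
\[
\sum_v\log\rho_v^{-1}\le C\bigl(h(\xi)+h^+(R^{(n)})+1\bigr)
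\]
and
\[
\|\phi_j-\xi_j\|_{v,t\rho_v}\le t\qquad(0<t\le1).
\]
The constant $C$ depends only on $N$ and the degrees of the $R_j$.
\end{lemma}

\begin{proof}
The equations $R^{(n)}$ define a scheme which is \'etale over $\mathbb A^u$ at $\xi$. It contains $X_n$, so the two agree near $\xi$.

For $j>u$, divide the $j$th equation by its derivative at $\xi$. Then $w=\phi_j-\xi_j$ satisfies
\[
w=\sum_{2|\alpha|+\beta\ge2}r_{\alpha\beta}z^\alpha w^\beta,
\]
where the finite tuple $r$ of all these coefficients has $h^+(r)\ll h(\xi)+h^+(R^{(n)})+1$. By induction, the coefficient of $z^\alpha$ in $w$ is a polynomial in $r$ of degree at most $2|\alpha|-1$, with non-negative integer coefficients. Its value when every entry of $r$ is $1$ grows at most exponentially in $|\alpha|$, by the implicit function theorem. So we may take $\rho_v^{-1}=c_v\max\{1,\|r\|_v\}^2$.
\end{proof}

\section{Vojta's inequality on the locus}

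Keep the notation of Section \ref{small}. Fix forms $P,Q$ of degree $\delta$ over $k$, neither vanishing identically on $X$; thus $P(x)Q(x)\ne0$. Fix also integers $m\ge2$, $b\ge1$ and $c=\pm1$, and put
\[
e=2b(m-1)+c.
\]
Once indices $n_1,\dots,n_m$ have been chosen, the subscript $n_i$ is abbreviated to $i$. Let $Z=X_1\times\dots\times X_m$, with projections $\mathrm{pr}_i$, and let $L_i=\mathrm{pr}_i^*L$. Given positive integers $a_1,\dots,a_m$, define line bundles, written additively, by
\[
\mathcal D_a=\sum_{i<j}(a_i\mathrm{pr}_i-a_j\mathrm{pr}_j)^*L,\qquad
\mathcal L_a=\sum_ia_i^2L_i,\qquad
M=b\mathcal D_a+c\mathcal L_a.
\]
By the theorem of the cube,
\begin{equation}\label{cube}
e\mathcal L_a-M\cong b\,\psi_a^*\mathcal O(1).
\end{equation}
For $d\ge1$, put $D_i=eda_i^2$.

\begin{definition}
Let $E$ be a non-empty set of pairs $(\nu,\nu')\in\mathbb Z_{\ge0}^m\times\mathbb Z_{\ge0}^m$ with $\delta(\nu_i+\nu_i')\le D_i$. An {\sl $E$-monomial} is a form of multidegree $(D_i)$ which is a monomial multiplied by $\prod_iP_i^{\nu_i}Q_i^{\nu'_i}$ for some $(\nu,\nu')\in E$. Here $P_i$ and $Q_i$ are written in the $i$th set of variables.

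Let $W(E)\subset H^0(Z,de\mathcal L_a)$ be the span of the $E$-monomials, and put
\[
V(E)=\{s\in H^0(Z,dM)\mid s\cdot H^0(Z,d(e\mathcal L_a-M))\subset W(E)\}.
\]
Write $p_{i,v}=|P_i(x_i)|_v/\|x_i\|_v^\delta$ and $q_{i,v}=|Q_i(x_i)|_v/\|x_i\|_v^\delta$. The {\sl gain} of $E$ is
\[
g(E)=-\sum_v\log\max_{(\nu,\nu')\in E}\prod_ip_{i,v}^{\nu_i}q_{i,v}^{\nu_i'}.
\]
\end{definition}

\begin{proposition}\label{vojta}
Let $\kappa>0$ and $\NN\in\UU$. There are indices $n_1,\dots,n_m\in\NN$, positive integers $a_i$, and a number $H$ with $H/2\le a_i^2H_i\le H$, such that the following holds for all large $d$ and all $E$. If
\begin{equation}\label{many}
\dim V(E)\ge\kappa\prod_i(da_i^2)^u,
\end{equation}
then $g(E)\le(cm+1)dH$.
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Constants, explicit or implied, may depend on the data fixed above and on $\kappa$. They do not depend on $\eta$, the $n_i$, the $a_i$, $d$ or $E$.

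\smallskip
\noindent1. {\sl Choice of points.} The unit sphere of $\Gamma\otimes\mathbb R$ is compact, so $x_n/\sqrt{H_n}$ has a limit. Choose the $n_i\in\NN$ in turn so that $x_i/\sqrt{H_i}$ is within $\eta$ of this limit, so that $y_i$, $P_i$, $Q_i$ and $R^{(n_i)}$ all have $h^+\le\eta H_i$, and so that
\[
H_1\ge c(\eta)/\eta,\qquad H_{i+1}\ge H_i/\eta.
\]
One more condition, which holds for almost all $n$ and is independent of $\eta$, is imposed in step 4. For large $H$, choose $a_i\in\mathcal A_\eta$ with $(1-\eta)H\le a_i^2H_i\le H$. Then $c(\eta)\sum_i a_i^2=O(\eta H)$, and
\begin{equation}\label{cone}
h(a_ix_i+a_jx_j)=(4+O(\eta))H.
\end{equation}
Let $\Psi=(\Psi_\ell)$ represent $\psi_a$ near $\mathbf x=(x_1,\dots,x_m)$ as in Lemma \ref{formulae}, numbered so that $\Psi_0(\mathbf x)\ne0$. Everything chosen so far is defined over one number field, independent of $d$ and $E$. Suppose now that (\ref{many}) holds and that $g(E)>(cm+1)dH$.

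\smallskip
\noindent2. {\sl The auxiliary forms.} Choose a basis of $W(E)$ consisting of $E$-monomials. We seek linear combinations $F_\ell$ of this basis with
\begin{equation}\label{system}
F_\ell\Psi_0^{bd}=F_0\Psi_\ell^{bd}\quad\text{on $Z$, for all $\ell$.}
\end{equation}
For large $d$ there are $O(\prod_i(da_i^2)^u)$ unknown coefficients. Let $t_\ell$ be the pull-back under $\psi_a$ of the $\ell$th coordinate. By (\ref{cube}), the map $s\mapsto(st_\ell^{bd})_\ell$ embeds $V(E)$ in the space of solutions. So, by (\ref{many}), the dimension of that space is at least a fixed proportion of the number of unknowns.

Both sides of (\ref{system}) have degree $O(da_i^2)$ in the $i$th set of variables. A form of degree $D$ which is non-zero on $X_i$ vanishes at $y_i$ to order at most $\Delta D$. Taking tensor products, (\ref{system}) is equivalent to the equality of the Taylor coefficients at $(y_1,\dots,y_m)$ with $|\alpha_i|\le Cda_i^2$ for all $i$. By Lemma \ref{eisenstein} and submultiplicativity, each of these linear equations has height
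\[
O\Bigl(d\,h^+(\Psi)+\sum_ida_i^2(\eta H_i+1)\Bigr)=O(\eta dH).
\]
For large $d$, Lemma \ref{siegel} gives a non-zero solution whose vector $f$ of coefficients has $h(f)=O(\eta dH)$. By (\ref{system}), $F_0$ is non-zero on $Z$.

\smallskip
\noindent3. {\sl The index is large.} Apply Lemma \ref{eisenstein} at $x_i$, and multiply the radius at $v$ by
\[
\frac{\min\{1,p_{i,v},q_{i,v}\}}{c_v\max\{1,\|P_i\|_v,\|Q_i\|_v\}}.
\]
Call the new radius $\rho_{i,v}$. For this radius, the expansions of $T_j$, $P_i$ and $Q_i$ have norms at most $c_v\|x_i\|_v$, $c_v|P_i(x_i)|_v$ and $c_v|Q_i(x_i)|_v$ respectively. The product formula gives
\[
\sum_v\log^+p_{i,v}^{-1}=\delta h(x_i)+\sum_v\log^+p_{i,v}=O(H_i),
\]
and similarly for $q_{i,v}$. Hence $\sum_v\log\rho_{i,v}^{-1}\le C_2H_i$.

Choose a monomial $z^\alpha$ in the expansion of $F_0$ at $\mathbf x$ for which $\iota=\sum_i|\alpha_i|/D_i$ is least. Let $\omega_\ell$ be the coefficient of $z^\alpha$ in $F_\ell$. By (\ref{system}) and the minimality of $\iota$,
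\[
\omega_\ell=\omega_0\bigl(\Psi_\ell(\mathbf x)/\Psi_0(\mathbf x)\bigr)^{bd}.
\]
So (\ref{cone}) gives
\[
h(\omega)=bd\sum_{i<j}h(a_ix_i+a_jx_j)=\bigl(2bm(m-1)+O(\eta)\bigr)dH.
\]
On the other hand, bounding a coefficient by the norm gives
\[
\|\omega\|_v\le\|f\|_v\prod_i(c_v\|x_i\|_v)^{D_i}\rho_{i,v}^{-|\alpha_i|}\cdot
\max_{(\nu,\nu')\in E}\prod_ip_{i,v}^{\nu_i}q_{i,v}^{\nu_i'},
\]
where the number of basis elements has been absorbed in $c_v$. Summing over $v$,
\[
h(\omega)\le\bigl(me+eC_2\iota+O(\eta)\bigr)dH-g(E).
\]
Since $me=2bm(m-1)+cm$, comparing the two gives $1\le eC_2\iota+O(\eta)$. For small $\eta$, therefore, $\iota\ge\sigma:=1/(2eC_2)$.

\smallskip
\noindent4. {\sl The product theorem.} Work in the chart where every $T_0$ equals $1$, on which $Z$ is finite of degree $\Delta^m$ over $(\mathbb A^u)^m$. The norm $\Phi$ of $F_0$ is a non-zero polynomial. The characteristic polynomial of $F_0$ has polynomial coefficients, so $F_0$ divides $\Phi$ in the local ring of $Z$ at $\mathbf x$.

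Since the $R_j$ are monic, a point of $X_i$ above $w_i\in\mathbb A^u$ has coordinates of absolute value at most $c_v\|R^{(n_i)}\|_v\max\{1,\|w_i\|_v\}$. For general $w$, the value $\Phi(w)$ is the product of the values of $F_0$ at the $\Delta^m$ points above $w$. Letting $w_i$ grow shows that $\Phi$ has degree at most $d_i=\Delta^mD_i$ in $w_i$. Taking $w$ in the unit polydisc at each place shows that $h(\Phi)=O(\eta dH)$. As a form of multidegree $(d_i)$, it has index at least $\sigma/\Delta^m$ at $(\pi(x_1),\dots,\pi(x_m))$.

Let $C_1$ be the constant of Theorem \ref{product} for this index. For small $\eta$ we have $d_i/d_{i+1}\ge1/(2\eta)\ge C_1$. So some $\pi(x_i)$ is a zero of a non-zero form of degree at most $C_1$ and height at most $C_3\eta H_i$.

The constants $C_1$ and $C_3$ are independent of $\eta$ and of the $n_i$. We may therefore require in step 1 that every $n_i$ satisfies Lemma \ref{generic} with $D=C_1$, and that $\eta<\eta_0/C_3$. This is a contradiction.
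\end{proof}

\section{Three dimension counts}

The first application of Proposition \ref{vojta} identifies the locus. It is a moving form of the Mordell--Lang theorem, and the count is the one used by Faltings \cite{faltings}. Related height inequalities appear in \cite{remond-vojta} and \cite{dill}, and a related result for tori in \cite{amz}. Recall that every abelian subvariety of $A_k$ is defined over $\Qb$.

\begin{proposition}\label{coset}
The locus $X$ is a translate of a non-zero abelian subvariety.
\end{proposition}

\begin{proof}
Suppose not, and let $B$ be the identity component of the stabilizer of $X$. The image of $X$ in $A/B$ has positive dimension, so the image of $x$ is not defined over $k$. Hence $\hat h_B(x_n)/H_n$ has a finite positive limit, and passing to $A/B$ does not change $k$. So assume that the stabilizer of $X$ is finite.

This stabilizer is $\bigcap_{\xi\in X}(X-\xi)$, so $\bigcap_{i=1}^m(X-\xi_i)$ is finite for some $m\ge2$ and some $\xi_i\in X$. The difference map $(\mathrm{pr}_i-\mathrm{pr}_j)_{i<j}$ on $X^m$ therefore has a finite non-empty fibre, and is generically finite. Write $\mathcal D$ and $\mathcal L$ for the bundles with every $a_i=1$, and put
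\[
I=(\mathcal D^{mu}\cdot X^m),\qquad I'=(\mathcal D^{mu-1}\cdot\mathcal L\cdot X^m).
\]
Then $I>0$. By flatness, these numbers are unchanged when $X^m$ is replaced by $Z$.

The bundles $\mathcal D_a$ and $\mathcal L_a$ are the pull-backs of $\mathcal D$ and $\mathcal L$ under $[a_1]\times\dots\times[a_m]$, and $[a_i]$ acts on $H_{2u}(A(\mathbb C),\mathbb Q)$ as multiplication by $a_i^{2u}$. So passing to $\mathcal D_a$ and $\mathcal L_a$ multiplies both numbers by $\prod_ia_i^{2u}$. Both bundles are nef. With $c=-1$, Siu's inequality \cite[Theorem 2.2.15 and Example 2.2.33]{lazarsfeld} gives
\[
h^0(Z,dM)\ge\frac{b^{mu-1}(bI-muI')+o(1)}{(mu)!}\prod_i(da_i^2)^u
\]
as $d\to\infty$. Fix $b>muI'/I$, and take $P=Q=T_0$ and $E=\{(0,0)\}$. For large $d$ every section of $de\mathcal L_a$ on $Z$ is a form, so $V(E)=H^0(Z,dM)$ and (\ref{many}) holds for a fixed $\kappa$. Proposition \ref{vojta} gives $0=g(E)\le(1-m)dH$, which is false.
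\end{proof}

From now on $X$ is a translate of an abelian subvariety $B$ of dimension $u$, and so is almost every $X_n$. Take $c=1$, so that $M$ is ample. Let $\mathbf I$ be the identity matrix and $\mathbf J$ the matrix of ones, both of size $m$, and put
\[
\Theta=b(m\mathbf I-\mathbf J)+\mathbf I.
\]
Identify $Z$ with $B^m$ by translation. The Hermitian form of $M$ is the tensor product of the matrix $(a_ia_j\Theta_{ij})$ with the form of $L|_B$. By Riemann--Roch,
\begin{equation}\label{chi}
\chi:=h^0(Z,dM)=h^0(B,L)^m(\det\Theta)^u\prod_i(da_i^2)^u,
\end{equation}
and, as polynomials in $s_1,\dots,s_m$,
\begin{equation}\label{mixed}
\frac{(dM+\sum_is_iL_i)^{mu}}{(mu)!}
=\chi\cdot\det\Bigl(\mathbf I+\operatorname{diag}\Bigl(\frac{s_i}{da_i^2}\Bigr)\Theta^{-1}\Bigr)^u.
\end{equation}
By (\ref{chi}), condition (\ref{many}) holds for a fixed $\kappa$ whenever $\dim V(E)\ge\chi/2$.

\begin{proposition}\label{gcd}
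If $P$ and $Q$ are forms of degree $\delta$ over $k$ which are coprime on $X$, then
\[
\lim h\bigl(P_n(x_n),Q_n(x_n)\bigr)/H_n=\delta.
\]
\end{proposition}

\begin{proof}
Coprimality implies that neither form vanishes on $X$. The limit is at most $\delta$; suppose it is $\delta-\gamma$ with $\gamma>0$. Let $\NN\in\UU$ consist of indices $n$ for which $P_n,Q_n$ are coprime on $X_n$ and
\[
\delta h(x_n)-h\bigl(P_n(x_n),Q_n(x_n)\bigr)\ge\gamma H_n/2.
\]
Fix integers $\theta>8/\gamma$ and $m\ge8u^2\theta^2\delta^2$, and take $b=1$. Then $e=2m-1>\theta\delta$. Put $\tau_i=\theta da_i^2$ and
\[
E=\{(\nu,\nu')\mid\nu_i+\nu'_i=\tau_i\text{ for all }i\}.
\]
The maximum which defines the gain may be taken separately for each $i$. So, for the choices made in Proposition \ref{vojta},
\[
g(E)=\sum_i\tau_i\Bigl(\delta h(x_i)-h\bigl(P_i(x_i),Q_i(x_i)\bigr)\Bigr)
\ge\frac{\theta\gamma m}{4}dH>(m+1)dH.
\]
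It remains to show that $\dim V(E)\ge\chi/2$ for large $d$.

Let $\mathcal I_i$ be the ideal sheaf generated by $P_i$ and $Q_i$ on the smooth variety $X_i$. At each common zero these forms give a regular sequence, so there is an exact sequence
\[
0\to(L^{D_i-\delta(\tau_i+1)})^{\oplus\tau_i}\to(L^{D_i-\delta\tau_i})^{\oplus(\tau_i+1)}
\to\mathcal I_i^{\tau_i}L^{D_i}\to0.
\]
For large $d$ the first term has no $H^1$, and the sections of the second are forms. Hence
\[
W(E)=\bigotimes_iH^0(X_i,\mathcal I_i^{\tau_i}L^{D_i}).
\]
By the K\"unneth formula, this is the space of sections of $de\mathcal L_a$ which lie in $\mathcal I_i^{\tau_i}\mathcal O_Z$ for every $i$. Thus $V(E)$ contains every section of $dM$ which lies in all of these $m$ ideals.

Let $Y_i\subset Z$ be the subscheme defined by $\mathcal I_i\mathcal O_Z$. If it is empty, the $i$th ideal imposes no condition. Otherwise its class is $\delta^2L_i^2$, and the $j$th graded piece for the powers of its ideal is a sum of $j+1$ copies of $\mathcal O_{Y_i}(-j\delta L_i)$. Each copy embeds in $\mathcal O_{Y_i}$, because a general section of $L_i$ is not a zero divisor on $Y_i$. So the number of conditions imposed is at most
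\[
\frac{\tau_i(\tau_i+1)}{2}h^0(Y_i,dM)
=(1+o(1))\,\tau_i^2\delta^2\,\frac{(dM)^{mu-2}\cdot L_i^2}{2(mu-2)!}.
\]
The last fraction is the coefficient of $s_i^2$ in (\ref{mixed}). Since $b=1$, we have $\Theta^{-1}=(\mathbf I+\mathbf J)/(m+1)$, and this coefficient is
\[
\chi\binom u2\Bigl(\frac{2}{(m+1)da_i^2}\Bigr)^2.
\]
Summing over $i$, the total number of conditions is at most
\[
(1+o(1))\frac{2u^2\theta^2\delta^2m}{(m+1)^2}\chi\le\bigl(\tfrac14+o(1)\bigr)\chi.
\]
So (\ref{many}) holds, contradicting Proposition \ref{vojta}.
\end{proof}

In the third count, all $m$ points are close to their targets at the same place. It is then enough for the section to vanish along the product of the targets, as in \cite{faltings}.

\begin{proposition}\label{local}
Let $P$ be a form of degree $\delta$ over $k$ with $P(x)\ne0$. Suppose that all the $x_n$ and $P_n$ are defined over one number field $K$, and let $w$ be a place of $K$. Then $\lim\lambda_w(P_n,x_n)/H_n=0$.
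\end{proposition}

\begin{proof}
Otherwise, since $P$ has small coefficients, there is a $\gamma>0$ with $p_{n,w}\le\exp(-\gamma H_n)$ for almost all $n$. Let $\beta$ be the weight of $w$ in $K$, and take $m=u+1$. Let $\NN\in\UU$ consist of such indices $n$ which also satisfy
\[
\sum_v\log^+p_{n,v}\le\beta\gamma H_n/(4m).
\]
Fix an integer $\theta>4(m+1)/(\beta\gamma)$. The integer $b$ will be chosen below, large enough that $e>\theta\delta$. Put $Q=P$, $\tau_i=\theta da_i^2$, and
\[
\Sigma=\Bigl\{\nu\in\mathbb Z_{\ge0}^m\Bigm|\sum_i\nu_i/\tau_i\ge1\Bigr\},\qquad
E=\{(\nu,0)\mid\nu\in\Sigma,\ \nu_i\le\tau_i\}.
\]
The places above $w$ contribute at least $\beta\gamma\theta dH/2$ to the gain, and the others at least $-\beta\gamma\theta dH/4$. So $g(E)>(m+1)dH$, and again it suffices to show that $\dim V(E)\ge\chi/2$.

Let $\mathcal J$ be the ideal sheaf on $Z$ generated by the $\prod_iP_i^{\nu_i}$ with $\nu\in\Sigma$. We claim that a section of $de\mathcal L_a$ which lies in $\mathcal J$ belongs to $W(E)$. Choose a basis of each $H^0(X_i,L^{D_i})$ adapted to divisibility by powers of $P_i$, and expand the section in the product basis. Let $\nu$ be a minimal vector of orders which occurs. By the K\"unneth formula, the section is non-zero modulo the ideal $(P_1^{\nu_1+1},\dots,P_m^{\nu_m+1})$. If $\nu\notin\Sigma$ then this ideal contains $\mathcal J$, which is impossible. So every vector of orders which occurs lies in $\Sigma$. Replacing each $\nu_i$ by $\min\{\nu_i,\tau_i\}$ proves the claim for large $d$. It follows that $V(E)$ contains every section of $dM$ which lies in $\mathcal J$.

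Let $Y\subset Z$ be defined by $P_1=\dots=P_m=0$. The sheaf $\mathcal O_Z/\mathcal J$ has a filtration with one graded piece $\mathcal O_Y(-\delta\sum_i\nu_iL_i)$ for each $\nu\notin\Sigma$. There are at most $\prod_i\tau_i$ of these, and each embeds in $\mathcal O_Y$. Also, $h^0(Y,dM)$ is asymptotic to $\delta^m$ times the coefficient of $s_1\cdots s_m$ in (\ref{mixed}). So the number of conditions is at most
\[
(1+o(1))(\theta\delta)^m\mu(b)\chi,
\]
where $\mu(b)$ is the coefficient of $s_1\cdots s_m$ in $\det(\mathbf I+\operatorname{diag}(s_i)\Theta^{-1})^u$.

As $b\to\infty$ we have $\Theta^{-1}\to\mathbf J/m$, so this polynomial tends to $(1+\sum_is_i/m)^u$, which has degree $u<m$. Hence $\mu(b)\to0$. Choosing $b$ with $(\theta\delta)^m\mu(b)\le1/4$ gives the required contradiction.
\end{proof}

\section{Moving targets}\label{targets}

The results of the last section are now turned into uniform inequalities.

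\begin{theorem}\label{main}
Let $\Gamma\subset A(\Qb)$ be a group of finite rank, where $A\ne0$, and fix $\delta\ge1$ and $\epsilon>0$. There are a constant $C$ and proper abelian subvarieties $B_1,\dots,B_s$ with the following property. If $x\in\Gamma$, and $F$ is a tuple of forms of degree $\delta$ over $\Qb$ which is coprime on $A$, then either

\noindent1. $\hat h_{B_j}(x)\le C(h(F)+1)$ for some $j$, or

\noindent2. $F(x)\ne0$ and $G(F,x)\le\epsilon\hat h(x)$.
\end{theorem}

The proof is given after the next lemma. If $A$ is simple then every $B_j$ is zero, and the trivial bound $G(F,x)\le\delta h(x)+h(F)$ deals with the first alternative.

\begin{corollary}
If $A$ is simple, then
\[
G(F,x)\le\epsilon\hat h(x)+C(h(F)+1)
\]
for all $x$ and $F$ as in Theorem \ref{main} with $F(x)\ne0$.
\end{corollary}

Given real numbers $w_n\ge1$, let $k_0\subset\Omega$ be the algebraically closed field of elements $(\xi_n)$ with $\lim h^+(\xi_n)/w_n<\infty$.

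\begin{lemma}\label{descent}
Let $x=(x_n)$ with $x_n\in\Gamma$. Suppose that $\hat h_B(x_n)/w_n\to\infty$ for every proper abelian subvariety $B$. Then $x$ lies on no proper closed subset of $A$ defined over $k_0$.
\end{lemma}

\begin{proof}
Use induction on $\dim A$. The hypothesis for $B=0$ shows that $H_n\to\infty$ and $k_0\subset k$. Suppose $x$ lies on a proper closed subset $V$ defined over $k_0$. Then $V$ contains the locus of $x$, which by Proposition \ref{coset} is a translate of an abelian subvariety $B$ with $0\ne B\ne A$.

The translates of $B$ contained in $V$ form a proper closed subset of $A/B$, defined over $k_0$, which contains the image of $x$. That image satisfies the hypothesis in $A/B$, so this contradicts the inductive assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are only countably many proper abelian subvarieties; list them as $B_1=0,B_2,\dots$, allowing repetition. If the theorem is false, then for each $n$ there are $x_n$ and $F_n$ for which the second alternative fails and
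\[
\hat h_{B_j}(x_n)>n\,w_n\quad(j\le n),\qquad\text{where }w_n=h(F_n)+1.
\]
By Lemma \ref{descent}, $x$ is a generic point of $A$ over $k_0$.

Select from $F_n$ a basis of its span, and scale it to have a coefficient equal to $1$. This gives a tuple of forms over $k_0$ which is coprime on $A$. Choose an integer linear combination $P$ of these forms which is non-zero on $A$. Choose another, $Q$, which vanishes on no component of the divisor of $P$. The common zeros of $P$ and $Q$ on $A$ form a set $Y$ of codimension at least two, defined over $k_0$.

By Proposition \ref{coset}, the locus $X$ of $x$ over $k$ is a fibre of $A\to A/B$ for some $B\ne0$. It lies above the image of $x$, which is generic over $k_0$. So $Y\cap X$ is empty, or has dimension at most
\[
\dim Y-\dim A/B\le\dim X-2.
\]
Thus $P$ and $Q$ are coprime on $X$. In particular $F_n(x_n)\ne0$ for almost all $n$, and Proposition \ref{gcd} gives
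\[
h(F_n(x_n))\ge h\bigl(P_n(x_n),Q_n(x_n)\bigr)-O(1)=(\delta+o(1))H_n.
\]
Hence $G(F_n,x_n)\le\epsilon H_n$ for almost all $n$, a contradiction.
\end{proof}

\begin{theorem}\label{faltingsmoving}
Suppose $A\subset\PP^N$ is defined over a number field $K$. Fix a finite set $S$ of places of $K$, and $\delta\ge1$, $\epsilon>0$. There is a constant $C$ such that
\[
\sum_{v\in S}\lambda_v(P,x)\le\epsilon\hat h(x)+C(h(P)+1)
\]
for all $x\in A(K)$ and all forms $P$ over $K$ of degree $\delta$ with $P(x)\ne0$.
\end{theorem}

\begin{proof}
Suppose that $x_n$ and $P_n$ violate the inequality with $C=n$, and scale $P_n$ to have a coefficient equal to $1$. The left-hand side is at most $\delta h(x_n)+h(P_n)+O(1)$, so $H_n/(h(P_n)+1)\to\infty$. Hence $P=(P_n)$ is defined over $k$. The group $A(K)$ has finite rank, so Proposition \ref{local} applies at each place in $S$. It shows that the left-hand side is $o(H_n)$, a contradiction.
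\end{proof}

\begin{corollary}
With the same notation, suppose that $x$ is $S$-integral for $P$, in the sense that $\lambda_v(P,x)=0$ for all $v\notin S$. Then $\hat h(x)\le C(h(P)+1)$, where $C$ depends only on $A\subset\PP^N$, $K$, $S$ and $\delta$.
\end{corollary}

\begin{proof}
By the product formula, the sum over $S$ is $\delta h(x)+h(P)$. Take $\epsilon=1/2$.
\end{proof}

\section{Elliptic divisibility sequences}

We end by returning to the elliptic form of (\ref{bczeq}). Let $E_1$ and $E_2$ be elliptic curves given by Weierstrass equations with integer coefficients. Let $R_i\in E_i(\mathbb Q)$, and assume that the multiples of $(R_1,R_2)$ are Zariski dense in $A=E_1\times E_2$. Write the $x$-coordinate of $nR_i$ as $\alpha_{i,n}/\beta_{i,n}^2$ in lowest terms.

\begin{theorem}\label{eds}
For each $\epsilon>0$ there is a constant $C$ with the following property. If $n\ge1$, and $(s_1,t_1)$ and $(s_2,t_2)$ are non-zero integer vectors with entries of absolute value at most $T$, then
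\[
\log\gcd\bigl(s_1\alpha_{1,n}+t_1\beta_{1,n}^2,\ s_2\alpha_{2,n}+t_2\beta_{2,n}^2\bigr)
\le\epsilon n^2+C\log 2T,
\]
unless both terms are zero.
\end{theorem}

\begin{proof}
Use the Segre embedding of the two plane cubics. Let $\ell_i=s_iU_i+t_iW_i$, where $(U_i:V_i:W_i)$ are the coordinates on $E_i$. Let $F$ consist of the products of $\ell_1$ with the coordinates on $E_2$, and of $\ell_2$ with the coordinates on $E_1$. These are linear forms in the Segre coordinates with finitely many common zeros on $A$, and $h(F)\le\log T$.

In primitive integer coordinates, $\ell_i(nR_i)=\pm\beta_{i,n}(s_i\alpha_{i,n}+t_i\beta_{i,n}^2)$. Put $x=(nR_1,nR_2)$. The greatest common divisor in the statement divides every entry of the non-zero vector $F(x)$, so its logarithm is at most
\[
\log2T+h(x)-h(F(x))\le\log 2T+G(F,x).
\]
Apply Theorem \ref{main}, with $\epsilon$ divided by $\hat h(R_1,R_2)$. The second alternative gives the result at once. By density $\hat h_{B_j}(R_1,R_2)>0$, so the first alternative gives $n^2\ll\log2T$. In that case the trivial bound $\log 2T+h(x)$ is enough.
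\end{proof}

For instance, the coefficients $s_i$ and $t_i$ may grow like $2^n$ or $n!$, and the greatest common divisor is still $\exp(o(n^2))$.

\begin{example}\label{sharp}
1. The exceptional cosets in Theorem \ref{main} must be allowed to move. In the setting above, take $x=(jR_1,nR_2)$, let $\ell_2=W_2$, and choose $\ell_1$ to vanish at $jR_1$. For fixed $j$, the height $h(F(x))$ is independent of $n$, so $G(F,x)/\hat h(x)\to1$ as $n\to\infty$. This happens on each of the cosets $\{jR_1\}\times E_2$, whose union is Zariski dense.

\noindent2. The term $Ch(P)$ in Theorem \ref{faltingsmoving} cannot be replaced by $o(h(P))$. Let $A(\mathbb Q)$ be infinite, and write $x\in A(\mathbb Q)$ in primitive integer coordinates. There is an integral linear form $P$ with $P(x)=1$ and $h(P)\le h(x)+O(1)$. For this form, $\lambda_\infty(P,x)\ge h(x)$.
\end{example}

\end{document}
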